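# Single-Server Private Information Retrieval over the Shuffle Channel: Achievable Costs and Cooperative Jamming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Private information retrieval from a single server is considered when many clients reach the server through an anonymous channel. The best previous information-theoretic scheme for an $n$-bit database costs $n^{\gamma}$ bits per client, for any fixed $\gamma>0$, and has inverse-polynomial privacy error with polynomially many clients. Whether the error can be made negligible, and whether the cost can be made polylogarithmic, have been open. We show that both are possible at once. For every fixed $\gamma>0$, a population of $n^{1+\gamma}$ clients can retrieve in one round, without decoding errors, with privacy error $2^{-\kappa}$, and with communication and computation polynomial in $\kappa$ and $\log n$. The scheme uses cooperative jamming: each client adds a few random queries, whose superposition hides the real queries of all clients. For any number $C$ of clients and $\kappa=n^{o(1)}$, the optimum cost is shown to be $1+n/C$ up to a factor $n^{o(1)}$. It is also shown that the number of messages must grow almost linearly with $\kappa$, and that every zero-error scheme contains a smooth code whose length is the total number of messages.

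## I. Introduction

Private information retrieval (PIR) lets a client read one bit of a remote $n$-bit database without disclosing which one. It was introduced by Chor, Goldreich, Kushilevitz and Sudan [1]. They showed that information-theoretic privacy is possible with sublinear communication when several non-colluding servers hold the database, but that a single server must send $n$ bits. Katz and Trevisan [2] related multi-server PIR to smooth and locally decodable codes. Under computational assumptions one server suffices [3], even with polylogarithmic server work after preprocessing [4].

In [5], Ishai, Kushilevitz, Ostrovsky and Sahai proposed anonymity as a resource for PIR. In their setting, now called the *shuffle model*, the server sees the queries of many clients in random order. Their clients send points of low-degree curves mixed with random points. Privacy is computational, and rests on the hardness of reconstructing curves from noisy samples. Another computational scheme was given in [6], and the weaker guarantee of differential privacy was studied in [7].

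The first information-theoretic scheme with sublinear cost in this model is due to Ishai, Kelkar, Lee and Ma [8]. For every $\gamma>0$, it has communication and computation $O(n^\gamma)$ per client and privacy error $1/\mathrm{poly}(n)$, using $\mathrm{poly}(n)$ clients. That work left two questions open. Can the error be negligible, that is $n^{-\omega(1)}$, with polynomially many clients? Can the cost be polylogarithmic? To our knowledge, [8] has remained the best unconditional result.

A different line of work concerns secrecy over multiple-access channels. Tekin and Yener [9] introduced *cooperative jamming*, in which some users transmit noise to protect the others. They observed that the eavesdropper is mainly affected by the total randomness that the users inject. They also observed that on a two-way channel the jamming does no harm to the intended receiver, who knows it.

In this paper, we carry these observations over to retrieval and answer both questions of [8] affirmatively. The shuffle channel is an adder channel, since the server sees the sum of the clients' histograms. The server is the eavesdropper. A client jams by sending random queries, and is not disturbed by them because it knows which answers to discard. The jamming needed to hide one client exceeds the size of the database, but the same jamming hides every client, so its cost can be shared. Once the total jamming covers the query space, $t$-wise independence of the real queries makes the leakage exponentially small in $t$. We obtain polylogarithmic cost and negligible error with $n^{1+\gamma}$ clients. We then prove converses which show that the exponent of $n$ in the number of clients is optimal, and that the number of messages can be brought within a factor $(\log n)^{1+\gamma}$ of optimal.

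Several ingredients are borrowed. The local decoder is the classical one for Reed–Muller codes [10], and mixing its queries with random points is the proposal of [5]. Cover noise also underlies the privacy blanket of [11], and orthogonal expansion of a likelihood ratio is standard in the study of planted problems [12]. Our contribution is the proof that dense, shared jamming makes such a scheme unconditionally private with negligible error, together with the resulting cost bounds and the converses.

Section II gives the model and definitions. Section III analyzes cooperative jamming for an arbitrary smooth code, and Section IV chooses the code to reduce the cost. Section V contains the converses. Section VI gives a numerical example, and Section VII concludes.

## II. System Model and Problem Statement

### A. The Shuffle Retrieval Channel

A server holds a database $D\in\{0,1\}^n$, $n\ge2$, which it may preprocess. Each of $C$ clients holds an index $i_c\in[n]\triangleq\{1,\dots,n\}$. The clients run the same algorithm, keep no state, and share no randomness. Retrieval takes one round.

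1. Each client uses its index and private coins to form $\ell$ messages from a finite alphabet.
2. The channel delivers the $C\ell$ messages to the server as a list in uniformly random order.
3. From $D$ and the list, the server computes a $b$-bit answer for every position of the list.
4. Each answer is returned to the sender of the corresponding message. Client $c$ outputs an estimate of $D_{i_c}$.

The *decoding error* $\delta$ is the largest probability, over databases, index vectors and clients, that an estimate is wrong. The *cost* is the number of bits sent and received by one client.

### B. Preliminary Definitions

Logarithms are to base 2, $h_2$ is the binary entropy function, and $\mathrm{TV}$ is total variation distance.

**Definition 1 (Privacy).** A scheme is *$\epsilon$-private* for $C$ clients if, for any two index vectors in $[n]^C$, the laws of the multiset of all messages are within distance $\epsilon$.

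This is the requirement of [8]. It hides which indices were requested, as well as who requested them. The messages do not depend on any action of the server, so the guarantee also holds against a server that deviates from the protocol. If further clients collude with the server, it applies with $C$ equal to the number of honest clients.

**Definition 2 (Smooth code).** Let $1\le t\le k$. A *$(k,t,M)$-smooth code* maps each database to a word of $M$ symbols and has a local decoder. On input $i$, the decoder draws positions $(Q_1,\dots,Q_k)\in[M]^k$ independently of $D$, such that:

1. any $t$ of the positions are independent and uniform on $[M]$;
2. $D_i$ is recovered with certainty from the symbols at these positions and the decoder's coins.

## III. Privacy Through Cooperative Jamming

Fix a $(k,t,M)$-smooth code and an integer $r\ge1$. Messages are pairs $(j,u)\in[k]\times[M]$, and we call $j$ the *label*.

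**Cooperative Jamming Scheme:**

1. A client with index $i$ runs the local decoder and sends the *real* messages $(j,Q_j)$, $j\in[k]$.
2. For every label $j$, it also sends $r$ *jamming* messages $(j,u)$, where the positions $u$ are independent and uniform on $[M]$.
3. The server answers $(j,u)$ with the $u$th symbol of the codeword.
4. The client discards the answers to its jamming messages and decodes.

Thus $\ell=(r+1)k$ and $\delta=0$. The total number of jamming messages with each label is $R\triangleq rC$.

**Theorem 1.** *If $R\ge kM$, the cooperative jamming scheme is $\epsilon$-private with*
$$
\epsilon\;\le\; C\,M^{-t/2}\left(\frac{kM}{R}\right)^{(t+1)/2}\;\le\; k\,M^{1-t/2}. \tag{1}
$$

*Proof:* We first consider the real messages of one client together with the jamming of all clients. Let $N_{j,u}$ count the copies of $(j,u)$ among these messages, and let $P_i$ be the law of $N=(N_{j,u})$ when the client's index is $i$.

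Let $\nu$ be the law of $N$ when every label carries $R+1$ independent uniform positions. Under $\nu$ the rows $N_j=(N_{j,u})_{u\in[M]}$ are independent, and each has the multinomial law
$$
\nu_j(N_j)=\frac{(R+1)!}{\prod_u N_{j,u}!}\,M^{-(R+1)} .
$$
Given $Q_j=v$, row $j$ consists of the position $v$ and $R$ uniform positions. Its probability is therefore
$$
\frac{R!\,N_{j,v}}{\prod_u N_{j,u}!}\,M^{-R}=\nu_j(N_j)\,\bigl(1+\xi_j(v)\bigr),
\qquad \xi_j(v)\triangleq\frac{MN_{j,v}}{R+1}-1 .
$$
The rows are independent given $(Q_1,\dots,Q_k)$. For $S\subseteq[k]$, let $p_{i,S}$ be the law of $(Q_j)_{j\in S}$ on index $i$. Averaging over the real positions and expanding the product gives
$$
\frac{P_i(N)}{\nu(N)}
=\sum_{v\in[M]^k}p_{i,[k]}(v)\prod_{j=1}^k\bigl(1+\xi_j(v_j)\bigr)
=\sum_{S\subseteq[k]}\;\sum_{v\in[M]^S}p_{i,S}(v)\prod_{j\in S}\xi_j(v_j). \tag{2}
$$

Fix two indices $i,i'$ and put $w_S=p_{i,S}-p_{i',S}$. By smoothness, $w_S=0$ when $|S|\le t$. When $|S|>t$, every value of $p_{i,S}$ and of $p_{i',S}$ is at most $M^{-t}$. Both vectors are nonnegative and sum to one, so
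$$
\|w_S\|_2^2\le\|p_{i,S}\|_2^2+\|p_{i',S}\|_2^2\le 2M^{-t}. \tag{3}
$$

Under $\nu$, the vectors $\xi_1,\dots,\xi_k$ are independent and have zero mean. From the covariance of a multinomial vector,
$$
\mathbb E_\nu\bigl[\xi_j(u)\xi_j(v)\bigr]=\frac{M\,\mathbf 1\{u=v\}-1}{R+1}.
$$
This matrix, call it $\Gamma$, is $M/(R+1)$ times an orthogonal projection. In particular, its operator norm is at most $M/R$.

Terms of (2) with different sets $S$ are orthogonal under $\nu$, since their product contains exactly one factor from some $\xi_j$. Hence
$$
\begin{aligned}
\mathbb E_\nu\!\left[\Bigl(\frac{P_i-P_{i'}}{\nu}\Bigr)^{2}\right]
&=\sum_{|S|>t}w_S^{\mathsf T}\,\Gamma^{\otimes|S|}\,w_S\\
&\le 2M^{-t}\sum_{s>t}\binom ks\Bigl(\frac MR\Bigr)^{s}\\
&\le 2M^{-t}\Bigl(\frac{kM}{R}\Bigr)^{t+1}\sum_{s\ge2}\frac1{s!},
\end{aligned}
$$
where we used (3), then $\binom ks\le k^s/s!$, $kM\le R$ and $t\ge1$. The last sum is less than one. By the Cauchy–Schwarz inequality,
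$$
\mathrm{TV}(P_i,P_{i'})=\tfrac12\,\mathbb E_\nu\Bigl|\frac{P_i-P_{i'}}{\nu}\Bigr|
\le M^{-t/2}\Bigl(\frac{kM}{R}\Bigr)^{(t+1)/2}. \tag{4}
$$

Now take two index vectors that differ at one client. The server's histogram is $N$ plus the histogram of the other clients' real messages. The latter is independent of $N$ and has the same law in both cases, so (4) also bounds the distance between the server's two views. Any two index vectors are joined by at most $C$ such changes, which proves the first inequality in (1). The second follows from $(t+1)/2\ge1$ and $C\cdot kM/R\le kM$. ∎

**Remark 1.** Every one of the $C$ steps above uses all $R$ jamming messages of each label. This reuse lets each client pay for only a $1/C$ share of the jamming. The first bound in (1) depends only on the total $R$, so clients with nothing to retrieve can supply the jamming instead, as the non-transmitting users do in [9].

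**Remark 2.** The proof applies to any $k$-server PIR scheme with queries in $[M]$ that is private against $t$ colluding servers. The message $(j,u)$ is answered as server $j$ would answer $u$. The right side of (3) becomes $2$, and the bound is $\epsilon\le C(kM/R)^{(t+1)/2}$.

## IV. Minimization of the Retrieval Cost

We now choose the code. We arrange the database as $L$ records of $B=\lceil n/L\rceil$ bits, and let a client retrieve the whole record that contains its bit.

**Theorem 2.** *Let $m,t\ge1$ be integers. Put $h=\max\{2,\lceil L^{1/m}\rceil\}$ and $k=tm(h-1)+1$. Let $q$ be the smallest power of two exceeding $k$, and let $M=q^m$. Then*
$$
k\le 2tmL^{1/m},\qquad L\le M\le(4tm)^mL. \tag{5}
$$
*Whenever $rC\ge kM$, there is a zero-error scheme with $(r+1)k$ messages of $\lceil\log(kM)\rceil$ bits each, answers of $B\log q$ bits, and*
$$
\epsilon\le M^{2-t/2}. \tag{6}
$$

*Proof:* We have $h\le2L^{1/m}$ and $h\le k\le tmh$, while $k<q\le2k$ and $h^m\ge L$. These give (5).

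Choose $H\subseteq\mathbb F_q$ with $|H|=h$, and assign the records to distinct points of $H^m$. For each $\beta\in[B]$, interpolate a polynomial $F_\beta$ in $m$ variables, of degree less than $h$ in each, whose value at the point of a record is the $\beta$th bit of that record. Its total degree is at most $m(h-1)$. The codeword has the symbol $(F_1(u),\dots,F_B(u))$ at each position $u\in\mathbb F_q^m$.

Fix distinct nonzero $\alpha_1,\dots,\alpha_k\in\mathbb F_q$. To read the record at the point $a$, the decoder draws independent uniform $v_1,\dots,v_t\in\mathbb F_q^m$ and sets
$$
g(z)=a+v_1z+\dots+v_tz^t,\qquad Q_j=g(\alpha_j).
$$
For any $t$ of the $\alpha_j$, the matrix with rows $(\alpha_j,\alpha_j^2,\dots,\alpha_j^t)$ is invertible. Thus any $t$ positions are independent and uniform. The polynomial $F_\beta(g(z))$ has degree at most $k-1$, so its $k$ received values determine $F_\beta(g(0))=F_\beta(a)$.

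The code is therefore $(k,t,M)$-smooth. Theorem 1 and $k<M$ give (6). ∎

The server stores the codeword and performs one table lookup per message. The client evaluates one curve and interpolates $B$ univariate polynomials.

**Remark 3.** This scheme has no privacy without jamming, however large $C$ is. If $r=0$, the server can add up the positions with label $j$ to obtain $\sum_c g_c(\alpha_j)$, where $g_c$ is the curve of client $c$. Interpolation then reveals the sum of the requested points.

**Theorem 3.** *Let $\kappa\ge1$ be an integer. Zero-error, $2^{-\kappa}$-private schemes exist with each of the following sets of parameters.*

*(a) For any $\gamma\in(0,1]$ and $C\ge n^{1+\gamma}$, the cost, the client's running time and the server's running time per client are $(\kappa+\log n)^{O(1/\gamma)}$. The server stores at most $n^{1+\gamma}$ symbols of $O(\gamma^{-1}\log(\kappa+\log n))$ bits.*

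*(b) For any $C\ge1$ and $\kappa=n^{o(1)}$, the cost is $(1+n/C)\,n^{o(1)}$.*

*(c) For any fixed $\gamma>0$ and $\log n\le\kappa\le(\log n)^{O(1)}$, polynomially many clients suffice for each client to send only $O(\kappa\log^\gamma n)$ messages. Messages have $O(\log n)$ bits and answers have $O(\log\log n)$ bits.*

*Proof:* (a) Take $L=n$ and $t=\lceil2\kappa/\log n\rceil+4$. Since $M\ge n$, (6) gives $\epsilon\le2^{-\kappa}$. Put
$$
w=4t\log n\le 8\kappa+20\log n,\qquad m=\lfloor\gamma\log n/\log w\rfloor .
$$
If $m=0$, then $n<w^{1/\gamma}$, and the client can download the whole database within the stated cost.

Otherwise, $\gamma\log n/(2\log w)\le m\le\log n$. Hence $n^{1/m}\le w^{2/\gamma}$ and $(4tm)^m\le w^m\le n^\gamma$. By (5),
$$
k\le w^{1+2/\gamma},\qquad M\le n^{1+\gamma}\le C .
$$
We may therefore take $r=k$. The cost and both running times are polynomial in $k$ and $\log n$, and a stored symbol has $\log q\le1+\log k$ bits.

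(b) Take $L=\min\{n,C\}$, so that $B\le1+n/C$, and take $t=2\kappa+4$. Since $M\ge2$, (6) gives $\epsilon\le2^{-\kappa}$. Put
$$
w=4t\log n,\qquad m=\Bigl\lceil\sqrt{\log n/\log w}\,\Bigr\rceil,\qquad \Lambda=w\,2^{\sqrt{\log n\,\log w}} .
$$
Then $m\le\log n$, and (5) gives $k\le wn^{1/m}\le\Lambda$ and $M\le w^mL\le\Lambda C$. Thus $r=\lceil\Lambda^2\rceil$ suffices, and the cost is $B\Lambda^{O(1)}$. Finally, $\kappa=n^{o(1)}$ implies $\log w=o(\log n)$, so $\Lambda=n^{o(1)}$.

(c) Take $L$ and $t$ as in (a), so that $t=O(\kappa/\log n)$. Take $r=1$ and $m=\lceil\log n/(\gamma\log\log n)\rceil$. Then $n^{1/m}\le\log^\gamma n$, and (5) gives $k=O(\kappa\log^\gamma n)$. Since $\log(4tm)=O(\log\log n)$, it also gives $M=n^{O(1)}$. Any $C\ge kM$ suffices. ∎

Part (a) with $\kappa=\lceil\log^2n\rceil$ answers both questions of [8]: the error is at most $n^{-\log n}$ and the cost is polylogarithmic. If the cost $n^\gamma$ of [8] is allowed, part (a) gives error $2^{-n^{\Omega(\gamma^2)}}$.

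## V. Limits of Anonymous Retrieval

The results of this section hold for every scheme in the model of Section II. We first show that negligible error forces the kind of $t$-wise privacy that Theorem 1 uses.

**Theorem 4.** *Consider an $\epsilon$-private scheme for $C$ clients, and let $1\le t\le\ell$. Let $\mu_{i,t}$ be the law of the multiset obtained by drawing $t$ of a client's $\ell$ messages at random without replacement, when its index is $i$. Then, for every $i$,*
$$
\mathrm{TV}(\mu_{i,t},\mu_{1,t})\le2\epsilon\,(4Ct)^t. \tag{7}
$$

*Proof:* Introduce a variable $z_u$ for each possible message $u$. For a polynomial in these variables, let $\|\cdot\|$ be the sum of the absolute values of its coefficients. This norm is submultiplicative.

Put $\theta=1/(4C\ell)$. To a multiset $U$ associate $\Phi_U=\prod_{u\in U}(1+\theta z_u)$, which has norm $(1+\theta)^{|U|}$. Let $G_i=\mathbb E\,\Phi_U$, where $U$ is the multiset sent by one client with index $i$, and let $G=G_1^{C-1}$.

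Under the index vector $(i,1,\dots,1)$, the polynomial of the server's multiset has expectation $G_iG$, because the clients are independent. Privacy therefore gives
$$
\|(G_i-G_1)G\|\le2\epsilon(1+\theta)^{C\ell}\le2\epsilon e^{1/4}.
$$
The polynomial $G$ has nonnegative coefficients and constant term one, so $\|G-1\|\le e^{1/4}-1$. Writing $G_i-G_1=(G_i-G_1)G-(G_i-G_1)(G-1)$, we obtain
$$
\|G_i-G_1\|\le\frac{2e^{1/4}}{2-e^{1/4}}\,\epsilon\le4\epsilon .
$$
The coefficients of degree $t$ in $G_i$ are $\theta^t\binom\ell t$ times the probabilities of $\mu_{i,t}$. Hence
$$
2\theta^t\binom\ell t\,\mathrm{TV}(\mu_{i,t},\mu_{1,t})\le4\epsilon,
$$
and $\binom\ell t\ge(\ell/t)^t$ gives (7). ∎

**Theorem 5.** *Consider an $\epsilon$-private scheme for $C$ clients with decoding error $\delta$.*

*(a) If $\delta+\epsilon\le1/2$, the download satisfies $\ell b\ge\bigl(1-h_2(\delta+\epsilon)\bigr)\,n/C$.*

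*(b) If $\delta\le1/10$ and $\ell b\le n/4$, then $\epsilon>(4C\ell)^{-\ell}/20$.*

*Proof:* Both parts follow from one application of the argument for random access codes [13]. Let $D$ be uniform. Let $W$ be a function of the clients' messages and of the channel's ordering that determines two things: the server's list, and a set of $s$ positions containing those of client 1. Suppose there is a law $\pi$ such that, for each $i$, the law of $W$ under some index vector with $i_1=i$ is within $\eta$ of $\pi$. We claim that, if $\delta+\eta\le1/2$,
$$
sb\ge\bigl(1-h_2(\delta+\eta)\bigr)\,n. \tag{8}
$$

Draw $W\sim\pi$ independently of $D$, and let $A$ be the server's answers at the $s$ positions. To estimate $D_i$ from $(W,A)$, sample the clients' coins and the ordering from their conditional law given $W$ under the index vector chosen for $i$, and run the decoder of client 1. If this conditional law is undefined, output zero.

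Were $W$ drawn under that index vector, the estimate would be wrong with probability at most $\delta$. Under $\pi$, it is therefore wrong with probability at most $\delta+\eta$. By Fano's inequality,
$$
n-sb\le H(D\mid W,A)\le\sum_{i=1}^nH(D_i\mid W,A)\le n\,h_2(\delta+\eta),
$$
which proves (8).

For (a), let $W$ be the list, and use the index vectors $(i,\dots,i)$. Privacy allows $\eta=\epsilon$, and $s=C\ell$.

For (b), let $W$ be the list together with the set of positions of client 1, so that $s=\ell$. Use the index vectors $(i,1,\dots,1)$. Then $W$ is obtained from the multiset of client 1 by a random map that does not depend on $i$. Theorem 4 with $t=\ell$ allows $\eta=2\epsilon(4C\ell)^\ell$. If $\epsilon\le(4C\ell)^{-\ell}/20$, then $\delta+\eta\le1/5$. In that case (8) gives $\ell b\ge(1-h_2(1/5))n>n/4$, a contradiction. ∎

Theorems 3(b) and 5(a) determine the optimum cost for every number of clients: for $\kappa\ge2$ with $\kappa=n^{o(1)}$, it is $1+n/C$ up to a factor $n^{o(1)}$. Theorem 5(a) also shows that polylogarithmic cost requires $n^{1-o(1)}$ clients.

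Theorem 5(b) rules out perfect privacy with sublinear download. With polynomially many clients, it shows that error $2^{-\kappa}$ requires $\Omega(\kappa/\log n)$ messages, so Theorem 3(c) is optimal within a factor $O(\log^{1+\gamma}n)$. A bound of similar form is known for anonymous summation [14].

The last result shows that a smooth code is also necessary.

**Theorem 6.** *A zero-error, $\epsilon$-private scheme for $C$ clients yields an $(\ell,1,C\ell)$-smooth code with $b$-bit symbols for a database of at least $(1-\epsilon)n$ bits.*

*Proof:* Call a list *good for $i$* if it has positive probability under the index vector $(i,\dots,i)$. By privacy, a list drawn under $(1,\dots,1)$ is good for any given $i$ with probability at least $1-\epsilon$. Hence some list $V$ is good for all $i$ in a set $I$ with $|I|\ge(1-\epsilon)n$. Set the bits of $D$ outside $I$ to zero, and encode the remaining bits by the server's $C\ell$ answers to $V$.

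For $i\in I$, fix an execution under $(i,\dots,i)$ that produces $V$. It partitions the positions into $C$ sets of size $\ell$, one for each client. Since the scheme has zero error, the answers in each set determine $D_i$. The local decoder chooses one of these sets uniformly and reads it in uniformly random order. Each of its positions is then uniform on $[C\ell]$. ∎

**Remark 4.** Reducing the population in Theorem 3(a) to $n\,\mathrm{polylog}\,n$, at polylogarithmic cost, would therefore produce a smooth code with polylogarithmic locality and length $n\,\mathrm{polylog}\,n$ bits. We know of no such code. The locally decodable codes of constant rate in [15], for example, use $\exp(O(\sqrt{\log n\log\log n}))$ queries.

## VI. Numerical Results

The table evaluates the scheme of Theorem 2 for $n=L=2^{20}$, $m=4$ and $r=1$, so that $h=32$ and $k=124t+1$. The error is the bound $kM^{1-t/2}$ from (1).

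| $t$ | $k$ | $M$ | Cost (bits) | Clients $kM$ | Privacy error |
|---|---|---|---|---|---|
| 4 | 497 | $2^{36}$ | 53,676 | $<2^{45}$ | $<2^{-27}$ |
| 8 | 993 | $2^{40}$ | 119,160 | $<2^{50}$ | $<2^{-110}$ |
| 16 | 1985 | $2^{44}$ | 262,020 | $<2^{55}$ | $<2^{-297}$ |

The error falls exponentially with $t$, while the cost grows almost linearly and the population grows polynomially. The populations are nevertheless far too large for deployment at this database size, and the value of the results is asymptotic.

## VII. Conclusions and Future Work

We have shown that a single server, accessed anonymously, supports information-theoretic PIR with polylogarithmic cost and negligible privacy error. The clients achieve this by sharing the work of jamming the server, and $n^{1+\gamma}$ of them suffice. We determined the optimum cost for every population size up to a factor $n^{o(1)}$. We also showed that both ingredients of the scheme, a short smooth code and approximately $t$-wise private queries, are necessary in one round.

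The factor $n^{\gamma}$ in the population remains, and by Theorem 6 its removal is a problem about locally decodable codes. It is also open whether the download can be brought within a constant factor of the record length, for long records and polynomially many clients. Finally, practical use would require smooth codes with much smaller overhead at moderate lengths.
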